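\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{qst}{Question}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\Zq{\ZZ[q^{\pm1}]}
\newcommand\bA{\mathbf{A}}
\newcommand\bb{\mathbf{b}}
\newcommand\cB{\mathcal{B}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\hU{\widehat{U}}
\newcommand\hL{\widehat{\mathcal{L}}}
\newcommand\tS{\widetilde{S}}
\newcommand\te{\tilde{e}}
\newcommand\tf{\tilde{f}}
\newcommand\inn{\mathrm{in}}
\newcommand\out{\mathrm{out}}
\DeclareMathOperator{\wt}{wt}
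\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\im}{im}

\title{The Tits alternative for Artin-Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Tits alternative for every Artin-Tits group of finite rank, in a strong form: a subgroup with no non-abelian free subgroup is finitely generated, virtually abelian and undistorted. If it lies in the colored group, it is free abelian. The proof embeds the colored group in a product of compact unitary groups. To do so, we use crystals to compare the action by spherical twists with Lusztig's action on a quantum group.
\end{abstract}
\maketitle

\section*{Introduction}

Throughout the paper, $\Gamma$ is a finite simplicial graph with vertex set $I$, and each edge $\{s,t\}$ carries an integer $m(s,t)\geq2$. These data present the Artin-Tits group
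\[
A_I=\Bigl\langle \sigma_s\ (s\in I)\ \Bigm|\ \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m(s,t)}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m(s,t)}\ \text{ for each edge }\{s,t\}\Bigr\rangle .
\]
Adding the relations $\sigma_s^2=1$ gives the Coxeter group $W_I$. We write $\theta_I:A_I\to W_I$ for the quotient map and $CA_I$ for its kernel, the \emph{colored} (or pure) group. The word length of $g\in A_I$ is $\ell_I(g)$. A finitely generated subgroup is \emph{undistorted} if its own word length is bounded by a multiple of $\ell_I$. Finally, $d$ is the largest cardinality of a subset of $I$ that generates a finite subgroup of $W_I$.

\begin{ex}\label{ex:braid}
In the braid group on four strands, $d=3$. The half twist $\Delta$ exchanges the commuting generators $\sigma_1$ and $\sigma_3$ by conjugation. The subgroup $\langle\sigma_1^2,\sigma_2^2\rangle$ is free of rank two, and $\langle\sigma_1^2,\sigma_3^2,\Delta^2\rangle$ is isomorphic to $\ZZ^3$. The subgroup $\langle\sigma_1\sigma_3^{-1},\Delta\rangle$ is the Klein bottle group, which is virtually abelian but not abelian.
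\end{ex}

The subgroups of $A_I$ that have been studied most are the parabolic ones. Godelle \cite{God} reduced the conjecture that they are closed under intersection to a statement about conjugation by colored elements. That conjecture was recently proved in \cite{OAI1}, and the $K(\pi,1)$ conjecture in \cite{OAI2}. Much less is known about arbitrary subgroups, for which the basic problem is the following (see for instance \cite{Mar}).

\begin{qst}\label{qst}
Does every Artin-Tits group satisfy the Tits alternative? That is, is every subgroup with no non-abelian free subgroup virtually solvable?
\end{qst}

In spherical type, a positive answer follows from linearity \cite{CW,Dig} and the theorem of Tits \cite{Tit}. Actions on non-positively curved complexes give a positive answer in FC type \cite{MP}, in large type \cite{OP} and in dimension two \cite{Mar}. We answer Question~\ref{qst} with no hypothesis on $\Gamma$, and we describe the solvable subgroups at the same time.

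\begin{thm}\label{main}
Let $G$ be a subgroup of $A_I$, not assumed to be finitely generated. Suppose that $G$ contains no free group of rank two.
\begin{enumerate}
\item The group $G$ has a normal subgroup of index at most $3^{d^2}$ that is free abelian of rank at most $d$.
\item The group $G$ is undistorted in $A_I$.
\item If $G\subseteq CA_I$, then $G$ is free abelian.
\end{enumerate}
\end{thm}

By Example~\ref{ex:braid}, the hypothesis in Point (iii) cannot be removed.

\begin{cor}\label{cor}
\begin{enumerate}
\item A subgroup of $A_I$ that is amenable, or satisfies a non-trivial law, is finitely generated and virtually abelian.
\item The centralizer of an abelian subgroup of $A_I$ has finite index in its normalizer.
\item If $g\neq1$ and $g^m$ is conjugate to $g^n$ in $A_I$, then $|m|=|n|$.
\item Given $\Gamma$ and finitely many words, one can decide whether the subgroup they generate contains a free group of rank two.
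\end{enumerate}
\end{cor}

Several of these properties are familiar from CAT(0) groups, but not every Artin-Tits group is CAT(0) \cite{OAI3}. As in \cite{God}, the main work takes place in the colored group. We fix an extension $v$, to an algebraic closure of $\QQ(q)$, of the order of vanishing at $q=0$. Hermitian forms over $\Zq$ refer to the involution $q\mapsto q^{-1}$.

\begin{thm}\label{rep}
There is a family of homomorphisms $\rho:CA_I\to GL_{n}(\Zq)$, with $n$ depending on $\rho$, whose kernels have trivial intersection, and such that each $\rho$ has the following properties.
\begin{enumerate}
\item Every $\rho(g)$ becomes the identity matrix at $q=1$.
\item The image of $\rho$ preserves a Hermitian form that is positive definite at $q=1$.
\item There is a constant $c$ such that $|v(\zeta)|\leq c\,\ell_I(g)$ for all $g\in CA_I$ and all eigenvalues $\zeta$ of $\rho(g)$.
\end{enumerate}
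\end{thm}

These representations are weight spaces of modules over a quantum group. Their dimensions are not bounded, and we do not claim that $CA_I$ is linear. The difficulty is to show that they separate the elements of $CA_I$. We start from a theorem of \cite{OAI1}, which says that a non-trivial element moves some projective module under the action by spherical twists. We then prove that the size of the resulting complex is the degree of a polynomial that can be read in the quantum group (Proposition~\ref{degree}).

The results of the preprints \cite{OAI1,OAI2} that enter the proof of Theorem~\ref{main} are stated as Theorems~\ref{detect} and~\ref{kpi}. Several other ideas come from earlier work. The braid action on sequences of crystal elements is due to Park \cite{Park} and to Kashiwara, Kim, Oh and Park \cite{KKOP2}, who proved in \cite{KKOP3} that their action on the bosonic extension is faithful in finite type. The link between reflection functors and crystals is due to Baumann and Kamnitzer \cite{BK}. Rigidity of the cohomology of a spherical object was exploited by Ishii and Uehara \cite{IU}. Specializing Lusztig's action to a commutative ring goes back to \cite{DKP}. Unitarity near $q=1$ appears in \cite{Squ} for the Burau representation, and congruences at $q=1$ are applied to colored groups of spherical type in \cite{Mari}. The use of stable length follows Gersten and Short \cite{GS}.

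Section~1 collects the results that we quote. Section~2 proves the degree formula. Theorem~\ref{rep} is proved in Section~3, and Theorem~\ref{main} and its corollary in Section~4.

\section{Background on zigzag algebras and quantum groups}

Let $J$ be a finite graph without loops, in which multiple edges are allowed. We also write $J$ for its vertex set. Set $c_{ii}=2$ and, for $i\neq j$, let $-c_{ij}$ be the number of edges between $i$ and $j$. We read $J$ as a Dynkin diagram: the group $A_J$ has generators $\sigma_i$, with $\sigma_i\sigma_j=\sigma_j\sigma_i$ if $c_{ij}=0$ and $\sigma_i\sigma_j\sigma_i=\sigma_j\sigma_i\sigma_j$ if $c_{ij}=-1$. If $(Y_i)_{i\in J}$ is any family of invertible transformations and $w$ is a word in the $\sigma_i^{\pm1}$, then $Y_w$ is the corresponding composite of the $Y_i^{\pm1}$.

\begin{df}
Each edge of $J$ gives two opposite arrows $a$ and $\bar a$. The \emph{zigzag algebra} $Z$ is the graded $\CC$-algebra with the following basis: orthogonal idempotents $e_i$ of degree $0$, an element $a=e_iae_j$ of degree $1$ for each arrow $a:i\to j$, and elements $z_i=e_iz_ie_i$ of degree $2$. If $a$ starts at $i$, then $a\bar a=z_i$. All other products of two basis elements of positive degree vanish.
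\end{df}

Set $P_i=Ze_i$. A \emph{complex} is a bounded cochain complex of finitely generated graded projective $Z$-modules, and $\simeq$ denotes homotopy equivalence. The \emph{spherical twist}
\[
B_iC=\mathrm{Cone}\,(P_i\otimes_\CC e_iC\longrightarrow C)
\]
is a self-equivalence of the homotopy category that commutes with both shifts. Its inverse is the shifted cone of a map from $C$ to $P_i\otimes e_iC$, where the internal degrees of the target are lowered by $2$ (see \cite[\S2.4]{OAI1}).

\begin{thm}[\cite{OAI1}]\label{detect}
There are a bipartite graph $J$ and pairwise disjoint subsets $O$ and $J_s$ $(s\in I)$ of $J$, with no edge inside any $J_s$, such that the following hold.
\begin{enumerate}
\item The substitution $\sigma_s\mapsto\prod_{i\in J_s}\sigma_i$ defines a homomorphism $\phi:A_I\to A_J$.
\item Let $w$ be obtained by this substitution from a word representing $g\in A_I$. If $B_wP_o\simeq P_o$ for every $o\in O$, then $g=1$.
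\end{enumerate}
\end{thm}

\begin{rmq}
Here is how this statement is read in \cite{OAI1}. Once dual bases of arrows are chosen for its trace, the algebra of \cite[\S2.2]{OAI1} is the zigzag algebra of a graph $J^0$. The sets $J_s$ and $O$ correspond to the colors $s$ and $f$. By \cite[\S2.3]{OAI1}, the two sides of a defining relation of $A_I$ become reduced expressions of the same element of a finite Coxeter group, which gives (i). Point (ii) is the stabilizer theorem $H(S,1)=A_X$, stated in \cite[\S1.2]{OAI1}, for $X=\emptyset$.

The graph $J^0$ need not be bipartite, so we take for $J$ its bipartite double cover, with vertex set $J^0\times\ZZ/2$. We replace $J_s$ by its preimage and $O$ by $O\times\{0\}$. Point (i) persists, because the subgraph on two colors is bipartite and therefore lifts to two disjoint copies. A graded module $M$ for $J^0$ is a graded module for $J$, where $e_{(i,\epsilon)}M$ is the part of $e_iM$ in degrees of parity $\epsilon$. This functor is fully faithful, sends $P_i$ to $P_{(i,0)}$, and turns $B_i$ into $B_{(i,0)}B_{(i,1)}$. So (ii) persists too.
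\end{rmq}

\begin{thm}[{\cite[Theorem~1.1]{OAI2}}]\label{kpi}
The Salvetti complex of $A_I$, which has dimension $d$, is aspherical. In particular, $A_I$ is torsion-free and does not contain $\ZZ^{d+1}$.
\end{thm}

From now on, $J$ is the graph of Theorem~\ref{detect}. Let $X$ be the free abelian group on symbols $\alpha_i,\Lambda_i$ $(i\in J)$, with the unimodular symmetric form given by $(\alpha_i,\alpha_j)=c_{ij}$, $(\alpha_i,\Lambda_j)=\delta_{ij}$ and $(\Lambda_i,\Lambda_j)=0$. Set $s_i\mu=\mu-(\mu,\alpha_i)\alpha_i$. Let $U$ be the quantum group over $\QQ(q)$ of this root datum \cite[\S3.1]{Lus}, with generators $E_i,F_i$ and $K_\nu$ $(\nu\in X)$. It has the triangular decomposition $U=U^-\otimes U^0\otimes U^+$. We write $K_i=K_{\alpha_i}$, and $E_i^{(r)},F_i^{(r)}$ for the divided powers. For $\beta=\sum n_i\alpha_i$, let $U^\pm_\beta$ be the part of $U^\pm$ of multidegree $(n_i)$, and set $|\beta|=\sum n_i$.

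Let $S_i$ be the automorphism $T'_{i,-1}$ of \cite[\S37.1]{Lus}. It satisfies
\[
S_i(K_\nu)=K_{s_i\nu},\qquad S_i(F_i)=-E_iK_i,\qquad S_i(E_i)=-K_i^{-1}F_i,
\]
and, for $j\neq i$, with sums over $r+r'=-c_{ij}$,
\begin{equation}\label{eq:S}
S_i(F_j)=\sum(-q)^{r'}F_i^{(r)}F_jF_i^{(r')},\qquad S_i(E_j)=\sum(-q)^{-r}E_i^{(r)}E_jE_i^{(r')}.
\end{equation}
Two skew derivations $\partial_i,\partial_i^*$ of $U^-$ are defined by
\begin{equation}\label{eq:comm}
(q-q^{-1})(E_iu-uE_i)=\partial_i^*(u)K_i-K_i^{-1}\partial_i(u).
\end{equation}
Lusztig's symmetric form on $U^-$ satisfies $(1,1)=1$ and
\begin{equation}\label{eq:form}
(\partial_iu,u')=(1-q^2)(u,F_iu'),\qquad(\partial_i^*u,u')=(1-q^2)(u,u'F_i).
\end{equation}

Let $\cB$ be the crystal $B(\infty)$ of $U^-$ \cite{Kas}, with highest element $1$, operators $\te_i,\tf_i$, functions $\varepsilon_i$, and their starred versions. We abbreviate $\te_i^{\,\varepsilon_i(b)}b$ to $\te_i^{\max}b$, and likewise with stars. Let $(G(b))_{b\in\cB}$ be the basis \emph{dual} to the canonical basis for the above form, and let $\bA$ be its $\Zq$-span. If $G(b)\in U^-_\beta$, we write $\wt(b)=\beta$. Set $y_i=(1-q^2)F_i$ and $y_i^{[n]}=q^{n(n-1)/2}y_i^n$, so that $y_i^{[n]}=G(\tf_i^n1)$. Let $\psi$ be the ring anti-automorphism of $U^-$ with $\psi(q)=q^{-1}$ and $\psi(F_i)=-qF_i$.

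The next proposition gathers standard facts from \cite{Kas,Lus,Lus96,Sai}. An account for the dual basis is in \cite[\S\S3--4]{Kim}, where the form is normalized differently.

\begin{prp}\label{dual}
\begin{enumerate}
\item $\bA$ is a subring of $U^-$. Its specialization $\cR=\bA\otimes_{\Zq}\QQ$ at $q=1$ is the graded dual of the enveloping algebra of the negative part of the Kac--Moody algebra. In particular, $\cR$ is a commutative domain, graded by $|\beta|$.
\item If $\wt(b)=\beta$, then $\psi(G(b))=q^{-(\beta,\beta)/2}G(b)$.
\item The $G(b)$ with $\varepsilon_i(b)=0$ form a basis of the subalgebra $\ker\partial_i$, and the same holds with stars. There is a bijection $\varsigma_i$ from $\{\varepsilon_i=0\}$ to $\{\varepsilon_i^*=0\}$ such that $S_i(G(b))=G(\varsigma_ib)$. Namely, $\varsigma_ib$ is the element $\tf_i^n(\te_i^*)^{\max}b$ of weight $s_i\wt(b)$.
\item If $\varepsilon_i(b)=0$, then
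\[
y_i^{[n]}G(b)\in G(\tf_i^nb)+\sum_{\varepsilon_i(b')<n}q\ZZ[q]\,G(b').
\]
If $\varepsilon_i^*(b)=0$, the same holds with stars for $G(b)y_i^{[n]}$.
\end{enumerate}
\end{prp}

The crystal also has a geometric description. A \emph{preprojective module} $H$ consists of finite-dimensional complex vector spaces $H(i)$ and maps $x_a:H(i)\to H(j)$ for the arrows $a:i\to j$. We require that all long enough composites of these maps vanish and that, for each $i$,
\begin{equation}\label{eq:pre}
\sum_{a\text{ starting at }i}x_{\bar a}x_a=0.
\end{equation}
No signs are needed here, since $J$ is bipartite. For a fixed $i$, the maps $x_a$ assemble into
\[
H(i)\xrightarrow{\ \out\ }\bigoplus_{a:i\to j}H(j)\xrightarrow{\ \inn\ }H(i),\qquad\inn\circ\out=0.
\]
Let $\soc_iH$ be the submodule $\ker(\out)$, supported at $i$. Let $\rad_iH$ be the submodule obtained by replacing $H(i)$ with $\im(\inn)$. We call $H$ \emph{rigid} if its isomorphism class is open in the variety of preprojective modules on the spaces $H(i)$.

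\begin{prp}[{\cite[\S5]{KS}}]\label{KS}
A rigid module $H$ determines an element $b(H)\in\cB$ of weight $\sum\dim H(i)\,\alpha_i$, which depends only on its isomorphism class. The modules $\rad_iH$ and $H/\soc_iH$ are rigid, and
\[
b(\rad_iH)=\te_i^{\max}b(H),\qquad b(H/\soc_iH)=(\te_i^*)^{\max}b(H).
\]
\end{prp}

Indeed, Kashiwara and Saito identify $\cB$ with the set of irreducible components of these varieties, and $b(H)$ is the closure of the class of $H$. They realize the two operators by correspondences whose projections are smooth. These projections are open, so open classes correspond to open classes.

Next, the \emph{bosonic extension} $\hU$ is the $\QQ(q)$-algebra with generators $F_{i,k}$ $(i\in J,\ k\in\ZZ)$. Its relations are the quantum Serre relations for each fixed $k$ and, for $k<l$,
\begin{equation}\label{eq:boson}
F_{i,k}F_{j,l}=q^{-(-1)^{k+l}c_{ij}}F_{j,l}F_{i,k}+\frac{\delta_{ij}\,\delta_{l,k+1}}{q^{-1}-q}.
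\end{equation}
(The generators used in \cite{KKOP1,KKOP2} are $q^{-1/2}(1-q^2)F_{i,k}$.) Let $\iota_k:U^-\to\hU$ be the homomorphism $F_i\mapsto F_{i,k}$. Products indexed by $k$ are written with $k$ \emph{decreasing} from left to right. We use only the following two facts about $\hU$.

\begin{prp}[{\cite{KKOP1}, \cite[\S\S2--3]{KKOP2}}]\label{boson}
\begin{enumerate}
\item The products $\prod_k\iota_k(u_k)$, with almost all $u_k$ equal to $1$, identify the vector space $\hU$ with the restricted tensor product of copies of $U^-$ indexed by $\ZZ$.
\item There is an automorphism $T_i$ of $\hU$ with $T_i(F_{i,k})=F_{i,k+1}$ and $T_i(\iota_k(u))=\iota_k(S_iu)$ for all $u\in\ker\partial_i$.
\end{enumerate}
\end{prp}

Finally, $\lambda\in X$ is \emph{dominant} if $(\lambda,\alpha_i)\geq0$ for all $i$. In that case, let $L=L(\lambda)$ be the simple $U$-module with highest weight vector $\eta_\lambda$ of weight $\lambda$. Its weight spaces $L_\mu$ have finite dimension. For fixed $i$, each $\xi\in L_\mu$ is uniquely a sum
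\begin{equation}\label{eq:string}
\xi=\sum_rF_i^{(r)}\eta_r,\qquad\eta_r\in L_{\mu+r\alpha_i},\quad E_i\eta_r=0,
\end{equation}
over the integers $r\geq0$ for which $r':=r+(\mu,\alpha_i)$ is non-negative.

\begin{prp}[{\cite[Chapters 5, 6, 19, 33, 37, 39]{Lus}, \cite{Kas}, \cite[\S11.4]{Kac}}]\label{modules}
\leavevmode
\begin{enumerate}
\item Every weight $\mu$ of $L$ satisfies $(\mu,\mu)\leq(\lambda,\lambda)$. If $(\lambda,\alpha_i)\geq|\beta|$ for all $i$, then $u\mapsto u\eta_\lambda$ is a bijection $U^-_\beta\to L_{\lambda-\beta}$.
\item The formula $S_i(F_i^{(r)}\eta_r)=(-1)^rq^{-r(r'+1)}F_i^{(r')}\eta_r$ defines an action of $A_J$ on $L$, and $S_i(u\xi)=S_i(u)S_i(\xi)$ for $u\in U$.
\item The divided powers generate from $\eta_\lambda$ a $\Zq$-form $L_\ZZ$ of $L$. It has free weight spaces and is stable under the $S_i^{\pm1}$. At $q=1$ it gives the simple highest weight module of the Kac--Moody algebra, on which $S_i$ acts as $\exp(F_i)\exp(-E_i)\exp(F_i)$.
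\item There are lattices $\cL_\mu\subseteq L_\mu$, over the local ring of $\QQ[q]$ at $q=0$, such that $\xi$ in \eqref{eq:string} lies in $\cL_\mu$ if and only if each $\eta_r$ lies in $\cL_{\mu+r\alpha_i}$.
\end{enumerate}
\end{prp}

\section{The degree formula}

We fix a vertex $o$ of $J$. The aim of this section is to show that $S_w(F_o)$ determines the size of the complex $B_wP_o$. We pass from complexes to crystals, then to $\hU$, and then, through the commutative ring $\cR$, to $U$.

Every complex is homotopy equivalent to a \emph{minimal} one, whose differential has coefficients of positive degree, and this minimal complex is unique up to isomorphism. Write it as $C=\bigoplus_iP_i\otimes V_i$, where $V_i$ is graded by cochain degree and by internal degree. Its differential has the form
\[
D(p\otimes\xi)=\sum_{a:i\to j}pa\otimes x_a\xi+pz_i\otimes t_i\xi\qquad(p\in P_i,\ \xi\in V_i)
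\]
for linear maps $x_a:V_i\to V_j$ and $t_i:V_i\to V_i$. The equation $D^2=0$ is exactly \eqref{eq:pre}. The \emph{level} of a homogeneous vector of $V_i$ is the sum of its two degrees. Each $x_a$ raises the cochain degree by one and preserves the level.

\begin{df}
The $k$-th \emph{layer} $H_k$ of $C$ is the preprojective module formed by the parts of level $k$ of the $V_i$, with the maps $x_a$. The \emph{size} of $C$ is $\sum_i\dim V_i$.
\end{df}

The degree zero coefficients of an isomorphism of minimal complexes intertwine the maps $x_a$. So the layers are well defined up to isomorphism.

\begin{lm}\label{rigid}
For every word $w$, each layer of $B_wP_o$ is rigid.
\end{lm}

\begin{proof}
Let $C$ be the minimal complex of $B_wP_o$. The internal degrees of $e_jP_o$ are even if $j$ is on the same side of $J$ as $o$, and odd otherwise. The twists and their inverses preserve this property, so it holds for the spaces $V_j$.

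Let $(x'_a)$ be a tangent vector at $H_k$ to the variety of preprojective modules. Then $\sum(x'_{\bar a}x_a+x_{\bar a}x'_a)=0$ at every vertex. Extend $x'_a$ by zero on the other levels, and set $D'(p\otimes\xi)=\sum_apa\otimes x'_a\xi$. As $Z$ vanishes in degree $3$, we get $DD'+D'D=0$. The map $x'_a$ preserves the level and changes the parity of the internal degree. Hence $D'$ is a sum of cocycles of odd cochain degree in the complex of all $Z$-linear endomorphisms of $C$.

Since $B_w$ is an equivalence, the cohomology of that complex is $e_oZe_o$, placed in cochain degree $0$. So $D'=Dh-hD$ for some $Z$-linear map $h$. Let $h_i\in\mathrm{End}(V_i)$ be the coefficient of $e_i$ in $h$. Comparing the coefficients of $a:i\to j$ gives $x'_a=x_ah_i-h_jx_a$. The $x_a$ preserve levels, so this equality still holds on $H_k$ when each $h_i$ is replaced by its diagonal block of level $k$. Thus every tangent vector at $H_k$ is tangent to the orbit of $H_k$ under change of bases, and this orbit is open.
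\end{proof}

\begin{lm}\label{twist}
Let $C$ be a minimal complex with layers $H_k$, and let $H'_k$ be the layers of $B_iC$. The bigraded spaces $V_j$ with $j\neq i$, and the maps $x_a$ between them, are the same for $C$ and for the minimal complex of $B_iC$. If $\inn$ and $\out$ are the maps of $H_k$ at $i$, then
\[
H'_k(i)=\ker(\inn)\oplus Q_k,\qquad\dim Q_k=\dim(H_{k-1}/\rad_iH_{k-1}).
\]
The outgoing map of $H'_k$ at $i$ is the inclusion on $\ker(\inn)$ and zero on $Q_k$. The first component of its incoming map is $\out\circ\inn$.
\end{lm}

\begin{proof}
We treat all levels together. Set $\widetilde V=\bigoplus_{a:i\to j}a\otimes V_j$. Then
\[
e_iC=(e_i\otimes V_i)\oplus\widetilde V\oplus(z_i\otimes V_i).
\]
Its differential sends $e_i\otimes\xi$ to $\out(\xi)+z_i\otimes t_i\xi$, and $\tilde\xi\in\widetilde V$ to $z_i\otimes\inn(\tilde\xi)$. The cone is $(P_i\otimes e_iC)\oplus C$, where the first summand is lowered by one in cochain degree and has differential $p\otimes\gamma\mapsto-p\otimes D\gamma+p\gamma$. So in the cone, $a\otimes\xi$ has the level of $\xi$, and $z_i\otimes\xi$ has that level plus one.

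The module $P_i\otimes(e_i\otimes V_i)$ and its image under the differential span a contractible subcomplex, which is a direct summand in each degree. We divide by it. This identifies $p\otimes\xi\in P_i\otimes V_i\subseteq C$ with $p\otimes(\out(\xi)+z_i\otimes t_i\xi)$. The quotient has multiplicity space $\widetilde V\oplus(z_i\otimes V_i)$ at $i$. The coefficients of degree at most one of its differential that involve the vertex $i$ are the following:
\begin{itemize}
\item the coefficient of $e_i$ is $-\inn:\widetilde V\to z_i\otimes V_i$;
\item the coefficient of $a:i\to j$ is the projection $\widetilde V\to V_j$, and is zero on $z_i\otimes V_i$;
\item the coefficient of $\bar a:j\to i$ is $(\out\circ x_{\bar a},\ t_ix_{\bar a})$.
\end{itemize}
Note that $\out$ takes its values in $\ker(\inn)$.

Choose bigraded complements $V'$ of $\ker(\inn)$ in $\widetilde V$, and $Q$ of $z_i\otimes\im(\inn)$ in $z_i\otimes V_i$. Divide in the same way by $P_i\otimes V'$ and its image. For $\tilde\xi=\sum a\otimes\xi_a$ in $V'$, this identifies $p\otimes z_i\otimes\inn(\tilde\xi)$ with $\sum pa\otimes\xi_a$, which creates only coefficients of degree two. The quotient is minimal and has multiplicity space $\ker(\inn)\oplus Q$ at $i$. Its layers are as stated.
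\end{proof}

Let $\widehat\cB$ be the set of sequences $\bb=(b_k)_{k\in\ZZ}$ in $\cB$ with almost all terms equal to $1$, and set $|\bb|=\sum_k|\wt(b_k)|$. Following \cite{Park,KKOP2}, define $R_i:\widehat\cB\to\widehat\cB$ by
\[
(R_i\bb)_k=(\tf_i^*)^{\varepsilon_i(b_{k-1})}\,\varsigma_i(\te_i^{\max}b_k).
\]
This is a bijection by Proposition~\ref{dual}(iii). Let $\bb_o$ be the sequence with $\tf_o1$ in position $0$ and $1$ elsewhere.

\begin{prp}\label{crystal}
If $H_k$ are the layers of $B_wP_o$, then $(b(H_k))_k=R_w\bb_o$. In particular, the size of $B_wP_o$ is $|R_w\bb_o|$.
\end{prp}

\begin{proof}
The sequence is defined by Lemma~\ref{rigid}, and it is $\bb_o$ for the empty word. Let $H'_k$ be the layers of $B_iB_wP_o$. It suffices to show that $(b(H'_k))_k=R_i(b(H_k))_k$ for every $w$, since the case of $\sigma_i^{-1}$ follows by applying this to $\sigma_i^{-1}w$.

Set $M=\rad_iH_k$ and $M'=H'_k/\soc_iH'_k$. Both are rigid, and $b(M)=\te_i^{\max}b(H_k)$. By Lemma~\ref{twist} we have $\soc_iH'_k=Q_k$, which has dimension $n=\varepsilon_i(b(H_{k-1}))$. So $b(H'_k)=(\tf_i^*)^nb(M')$, and it remains to prove that $b(M')=\varsigma_ib(M)$.

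The modules $M$ and $M'$ agree away from $i$, while $M(i)=\im(\inn)$ and $M'(i)=\ker(\inn)$. Hence $\wt b(M')=s_i\wt b(M)$. The map $\out$ induces an isomorphism from $M/\soc_iM$ to $\rad_iM'$, whose space at $i$ is $\im(\out\circ\inn)$. By Proposition~\ref{KS}, this gives $\te_i^{\max}b(M')=(\te_i^*)^{\max}b(M)$. The description of $\varsigma_i$ in Proposition~\ref{dual}(iii) concludes the proof.
\end{proof}

We now move to $\hU$. The elements $G(\bb)=\prod_k\iota_k(G(b_k))$ form a basis of it. Let $\hL$ be their $\ZZ[q]$-span. The next lemma is in the spirit of \cite[\S3]{KKOP2}. We give a direct proof, which needs no ring structure on an integral form of $\hU$.

\begin{lm}\label{lattice}
We have $T_i\hL=\hL$, and $T_iG(\bb)\equiv G(R_i\bb)$ modulo $q\hL$.
\end{lm}

\begin{proof}
For $b\in\cB$, set
\[
G'(b)=y_i^{[\varepsilon_i(b)]}\,G(\te_i^{\max}b),\qquad G''(b)=G((\te_i^*)^{\max}b)\,y_i^{[\varepsilon_i^*(b)]},
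\]
and define $G'(\bb)$ and $G''(\bb)$ as ordered products in the same way as $G(\bb)$. By Proposition~\ref{dual}(iv), both families are $\ZZ[q]$-bases of $\hL$, congruent to $(G(\bb))$ modulo $q\hL$. By Proposition~\ref{boson}(ii),
\[
T_i\,\iota_k(G'(b_k))=\iota_{k+1}\bigl(y_i^{[\varepsilon_i(b_k)]}\bigr)\ \iota_k\bigl(G(\varsigma_i\te_i^{\max}b_k)\bigr).
\]
When these are multiplied with $k$ decreasing, the factors are already in order. Regrouping them gives $T_iG'(\bb)=G''(R_i\bb)$.
\end{proof}

The lemma only controls $T_w$ modulo $q$. The following argument turns this into exact information on the terms of highest degree.

\begin{prp}\label{leading}
For every word $w$, the difference $T_wG(\bb_o)-G(R_w\bb_o)$ is a $\ZZ[q]$-linear combination of elements $G(\bb)$ with $|\bb|<|R_w\bb_o|$.
\end{prp}

\begin{proof}
The defining relations of $\hU$ are preserved by the anti-automorphism $\psi$ given by $\psi(q)=q^{-1}$ and $\psi(F_{i,k})=-qF_{i,k}$. By \eqref{eq:S}, we have $\psi(S_iF_j)=-q\,S_iF_j$ for $j\neq i$. So $\psi$ commutes with $T_i$ on the generators, hence everywhere. Also, $\hU$ is graded by giving $F_{i,k}$ the weight $(-1)^k\alpha_i$, and $T_i$ acts on weights as $s_i$.

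Let $\bb\in\widehat\cB$ and $\beta_k=\wt(b_k)$, so that $G(\bb)$ has weight $\mu=\sum(-1)^k\beta_k$. By Proposition~\ref{dual}(ii), $\psi(G(\bb))$ is the product of the same factors in the opposite order, multiplied by $\prod_kq^{-(\beta_k,\beta_k)/2}$. We restore the order using \eqref{eq:boson}. This contributes a factor $q^{-(-1)^{k+l}(\beta_k,\beta_l)}$ for each $k<l$, together with terms that involve fewer generators. Therefore
\begin{equation}\label{eq:psi}
\psi(G(\bb))\in q^{-(\mu,\mu)/2}G(\bb)+\sum_{|\bb'|<|\bb|}\QQ(q)\,G(\bb').
\end{equation}

Write $Y=T_wG(\bb_o)=\sum p_\bb(q)G(\bb)$. By Lemma~\ref{lattice}, each $p_\bb$ lies in $\ZZ[q]$, and its constant term is $1$ if $\bb=R_w\bb_o$ and $0$ otherwise. All the $G(\bb)$ that occur have weight $\mu=s_w\alpha_o$, and $(\mu,\mu)=2$. Moreover $\psi(Y)=q^{-1}Y$, because this holds for $G(\bb_o)$.

Take $\bb$ with $p_\bb\neq0$ and $|\bb|$ maximal. Comparing the coefficients of $G(\bb)$ in $\psi(Y)=q^{-1}Y$ by means of \eqref{eq:psi} gives $p_\bb(q^{-1})=p_\bb(q)$. So the polynomial $p_\bb$ is a non-zero constant. Hence $\bb=R_w\bb_o$ and $p_\bb=1$.
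\end{proof}

Write $[u]$ for the image in $\cR$ of $u\in\bA$. Set $\bA_i=\bA\cap\ker\partial_i$ and $\bA_i^*=\bA\cap\ker\partial_i^*$. By Proposition~\ref{dual}, $S_i$ is a ring isomorphism from $\bA_i$ to $\bA_i^*$, and
\begin{equation}\label{eq:dec}
\bA=\bigoplus_{n\geq0}y_i^n\bA_i=\bigoplus_{n\geq0}\bA_i^*y_i^n.
\end{equation}
So $\cR$ is a polynomial ring in $[y_i]$ over the specialization of either subring. It follows that there is a unique ring automorphism $\tau_i$ of $\cR$ with
\[
\tau_i[y_i]=[y_i],\qquad\tau_i[u]=[S_iu]\quad(u\in\bA_i).
\]

\begin{prp}\label{degree}
For every word $w$, the size of $B_wP_o$ is equal to the degree of $\tau_w[y_o]$ in the graded ring $\cR$.
\end{prp}

\begin{proof}
Define $\pi:\hL\to\cR$ by $\pi(\sum p_\bb G(\bb))=\sum p_\bb(1)\prod_k[G(b_k)]$. By multilinearity, $\pi$ sends $G'(\bb)$ and $G''(\bb)$ to the products of the images of their factors. So the equality $T_iG'(\bb)=G''(R_i\bb)$ shows that $\pi T_i=\tau_i\pi$. Hence $\tau_w[y_o]=\pi(T_wG(\bb_o))$.

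By Proposition~\ref{leading}, this element is $\pi(G(R_w\bb_o))$ plus terms of degree less than $|R_w\bb_o|$. Now $\pi(G(R_w\bb_o))$ is homogeneous of degree $|R_w\bb_o|$. It is not zero, because it is a product of basis elements in a domain. We conclude by Proposition~\ref{crystal}.
\end{proof}

\begin{ex}
Suppose that $c_{io}=-1$. The minimal complex of $B_i^2P_o$ has the form $P_i\to P_i\to P_o$, with levels $1,0,0$. Set $u=S_i(y_o)\in\bA_i^*$ and $u'=S_i^{-1}(y_o)\in\bA_i$. Then $y_iy_o=u+qu'$. Therefore $\tau_i^2[y_o]=[y_i][u]-[y_o]$, which has degree $3$.
\end{ex}

It remains to see that $\tau_w[y_o]$ can be read in $U$. Let $\omega$ be the involutive automorphism of $U$ given by
\[
\omega(F_j)=-q^{-1}E_j,\qquad\omega(E_j)=-qF_j,\qquad\omega(K_\nu)=K_{-\nu}.
\]
The formulas defining $S_i$ show that $\omega S_i=S_i\omega$, and that
\[
\omega(y_i)=(q-q^{-1})E_i,\qquad S_i(y_i)=q\,\omega(y_i)K_i,\qquad S_i(\omega(y_i))=q\,y_iK_i^{-1}.
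\]
Let $\cM$ be the $\Zq$-span of the elements $u\,\omega(u')K_\nu$ with $u,u'\in\bA$. By the triangular decomposition, there is an additive map $\pi':\cM\to\cR$ that sends each such element to $[u][u']$.

\begin{lm}\label{special}
We have $S_i\cM=\cM$ and $\pi'S_i=\tau_i\pi'$.
\end{lm}

\begin{proof}
The module $\cM$ is stable under left multiplication by $u\in\bA$ and by $K_\nu$. Under $\pi'$, these operations become multiplication by $[u]$ and by $1$. By \eqref{eq:form}, both $\partial_i$ and $\partial_i^*$ map $\bA$ into $(1-q^2)\bA$. So \eqref{eq:comm} gives
\begin{equation}\label{eq:almost}
\omega(y_i)u-u\,\omega(y_i)\in(1-q^2)(\bA K_i+\bA K_i^{-1})\qquad(u\in\bA).
\end{equation}
Hence $\cM$ is also stable under left multiplication by $\omega(y_i)$, which becomes multiplication by $[y_i]$.

By \eqref{eq:dec}, $\cM$ is spanned by the elements $y_i^nu\,\omega(y_i^{n'}u')K_\nu$ with $u,u'\in\bA_i$. The image of such an element under $S_i$ is
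\[
(q\,\omega(y_i)K_i)^n\,S_i(u)\,(q\,y_iK_i^{-1})^{n'}\,\omega(S_iu')K_{s_i\nu}.
\]
It is obtained from $\omega(S_iu')K_{s_i\nu}\in\cM$ by the above left multiplications. So it lies in $\cM$, and $\pi'$ sends it to $[y_i]^{n+n'}[S_iu][S_iu']$. This proves that $S_i\cM\subseteq\cM$ and $\pi'S_i=\tau_i\pi'$.

For the other inclusion, $\cM$ is stable under right multiplication by $\omega(\bA)$ and by the $K_\nu$. It is also stable under right multiplication by $y_i$, as one sees by applying $\omega$ to \eqref{eq:almost}. It is spanned by the elements $uy_i^n\,\omega(u'y_i^{n'})K_\nu$ with $u,u'\in\bA_i^*$. The image of such an element under $S_i^{-1}$ is obtained from $S_i^{-1}(u)\in\bA$ by these right multiplications, so it lies in $\cM$.
\end{proof}

\begin{cor}\label{key}
Let $w$ be a word that does not involve $\sigma_o^{\pm1}$. If $S_w(F_o)=\pm q^nF_o$ for some integer $n$, then $B_wP_o\simeq P_o$.
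\end{cor}

\begin{proof}
By Lemma~\ref{special}, $\tau_w[y_o]=\pi'(S_wy_o)=\pm[y_o]$. So $B_wP_o$ has size $1$ by Proposition~\ref{degree}. By Lemma~\ref{twist}, no letter of $w$ changes the bigraded space $V_o$. Hence the minimal complex of $B_wP_o$ is $P_o$.
\end{proof}

\section{Unitary representations of the colored group}

Let $\lambda$ be dominant and $L=L(\lambda)$. We rescale Lusztig's operators by setting
\[
\tS_i\,\xi=(-q)^{\max(0,-(\mu,\alpha_i))}\,S_i\,\xi\qquad(\xi\in L_\mu).
\]
In the notation of \eqref{eq:string}, with $p=\min(r,r')$, this reads
\begin{equation}\label{eq:tS}
\tS_i(F_i^{(r)}\eta_r)=(-1)^p\,q^{-rr'-p}\,F_i^{(r')}\eta_r.
\end{equation}
The purpose of the rescaling is to keep the exponent of $q$ bounded along an infinite orbit of weights.

The $\tS_i$ still satisfy the relations of $A_J$. Indeed, on $L_\mu$ both sides of a relation are multiplied by the product of the scalars $(-q)^{\max(0,-(\mu,\gamma))}$, where $\gamma$ runs over $\alpha_i,\alpha_j$ if $c_{ij}=0$, and over $\alpha_i,\alpha_i+\alpha_j,\alpha_j$ if $c_{ij}=-1$. So $A_I$ acts on $L_\ZZ$ through $\phi$, and it permutes the weight spaces.

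The group $CA_I$ is generated by the conjugates of the $\sigma_s^2$, and $\sigma_s^2$ acts as $\prod_{i\in J_s}\tS_i^2$. Hence $CA_I$ fixes every weight. Choosing a basis of $L_\ZZ\cap L_\mu$, we obtain a homomorphism
\[
\rho_{\lambda,\mu}:CA_I\longrightarrow GL_n(\Zq),\qquad n=\dim L_\mu.
\]

\begin{prp}\label{separate}
An element of $CA_I$ that lies in the kernel of every $\rho_{\lambda,\mu}$ is trivial.
\end{prp}

\begin{proof}
Let $g$ be such an element, let $w$ be a word as in Theorem~\ref{detect}(ii), and let $o\in O$. On every $L(\lambda)_\mu$, the operator $S_w$ is a scalar $(-q)^{n(\mu)}$. Here $n(\mu)$ is a sum of terms $\pm\max(0,(\mu,\gamma))$, over a finite list of real roots $\gamma$ that depends only on $w$. Each root is positive or negative, so $n$ agrees on the dominant weights with a linear form $n_0:X\to\ZZ$. Set
\[
u=S_w(F_o)-(-q)^{-n_0(\alpha_o)}F_o.
\]
This element has weight $-\alpha_o$. The identity $S_w(F_o\xi)=S_w(F_o)S_w(\xi)$ shows that $u$ annihilates $L(\lambda)_\mu$ whenever $\mu$ and $\mu-\alpha_o$ are dominant.

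Suppose that $u\neq0$. Choose $\beta$ with $|\beta|$ minimal such that $u$ has a non-zero component in $U^-U^0U^+_\beta$. Write this component as $\sum u^-_k\,h_{kl}\,u^+_l$, where $(u_k^-)$ is a basis of $U^-_{\beta+\alpha_o}$, $(u_l^+)$ is a basis of $U^+_\beta$, and $h_{kl}\in U^0$. Take $\lambda$ with all $(\lambda,\alpha_i)$ large. Then $\lambda-\beta$ and $\lambda-\beta-\alpha_o$ are dominant. By Proposition~\ref{modules}(i), the vectors $u_k^-\eta_\lambda$ are linearly independent and $\dim L_{\lambda-\beta}=\dim U^+_\beta$.

As $L$ is simple, no non-zero vector of $L_{\lambda-\beta}$ is annihilated by $U^+_\beta$. So there are vectors $\xi_l\in L_{\lambda-\beta}$ with $u^+_{l'}\xi_l=\delta_{ll'}\eta_\lambda$. The other components of $u$ annihilate $\xi_l$, by the choice of $\beta$. Therefore
\[
0=u\,\xi_l=\sum_kh_{kl}(\lambda)\,u_k^-\eta_\lambda,
\]
where $h_{kl}(\lambda)$ is obtained by replacing $K_\nu$ with $q^{(\nu,\lambda)}$. Thus $h_{kl}(\lambda)=0$ for all these $\lambda$. They form a semigroup that generates $X$, on which the characters $\lambda\mapsto q^{(\nu,\lambda)}$ are distinct, hence linearly independent. So all the $h_{kl}$ vanish, which is a contradiction.

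Hence $u=0$, and Corollary~\ref{key} gives $B_wP_o\simeq P_o$. This holds for every $o\in O$, so $g=1$ by Theorem~\ref{detect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rep}]
We take the family of all $\rho=\rho_{\lambda,\mu}$. By Proposition~\ref{separate}, it remains to check the three properties.

(i) At $q=1$, Proposition~\ref{modules}(iii) shows that $S_i^2$ acts as the element $-1$ of $SL_2$, that is, as $(-1)^{(\nu,\alpha_i)}$ in weight $\nu$. In that weight, $\tS_i^2=(-q)^{|(\nu,\alpha_i)|}S_i^2$. So $\tS_i^2$ is the identity on $L_\ZZ/(q-1)L_\ZZ$. The same then holds for every element of $CA_I$.

(ii) Let $u\mapsto u^\dagger$ be the ring anti-automorphism of $U$ that exchanges $E_i$ and $F_i$ and inverts $q$ and the $K_\nu$. Define $\langle u\eta_\lambda,u'\eta_\lambda\rangle$ as the coefficient of $\eta_\lambda$ in $u'^\dagger u\,\eta_\lambda$. This is the contravariant Hermitian form on $L$, for which $u^\dagger$ is the adjoint of $u$. It takes values in $\Zq$ on $L_\ZZ$. At $q=1$ it is the contravariant form of a simple integrable highest weight module, which is positive definite \cite[Theorem~11.7]{Kac}.

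Since $E_i\eta_r=0$, the summands of \eqref{eq:string} with different $r$ are orthogonal. For a given $r$ we have, with a quantum binomial coefficient,
\[
\langle F_i^{(r)}\eta_r,F_i^{(r)}\eta'_r\rangle=\begin{bmatrix}r+r'\\r\end{bmatrix}\langle\eta_r,\eta'_r\rangle=\langle F_i^{(r')}\eta_r,F_i^{(r')}\eta'_r\rangle.
\]
The scalar in \eqref{eq:tS} is inverted by $q\mapsto q^{-1}$. So $\tS_i$ is an isometry from $L_\nu$ to $L_{s_i\nu}$ for every $\nu$, and $\rho$ preserves the form on $L_\mu$.

(iii) Set $c_0=(\lambda,\lambda)-(\mu,\mu)$, and let $\nu$ lie in the orbit of $\mu$ under the reflections $s_j$. Suppose that a non-zero $\eta_r$ occurs in the decomposition \eqref{eq:string} of a vector of $L_\nu$. Then $\nu+r\alpha_i$ is a weight of $L$, so Proposition~\ref{modules}(i) gives
\[
(\mu,\mu)+2rr'=(\nu+r\alpha_i,\nu+r\alpha_i)\leq(\lambda,\lambda).
\]
Hence $0\leq rr'+p\leq2rr'\leq c_0$. By \eqref{eq:tS} and Proposition~\ref{modules}(iv), both $\tS_i$ and $\tS_i^{-1}$ map $\cL_\nu$ into $q^{-c_0}\cL_{s_i\nu}$. Set $c=c_0|J|$. Then $q^{c\,\ell_I(g)}\rho(g)$ maps the lattice $\cL_\mu$ into itself, so $v(\zeta)\geq-c\,\ell_I(g)$ for every eigenvalue $\zeta$ of $\rho(g)$. Applying this to $g^{-1}$ gives the upper bound.
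\end{proof}

\section{Subgroups with no free subgroup}

We first draw the consequences of Theorem~\ref{rep} for a single representation, then for abelian subgroups of $CA_I$.

\begin{lm}\label{one}
Let $\rho$ be one of the representations of Theorem~\ref{rep}, and let $g\in CA_I$.
\begin{enumerate}
\item Over an algebraic closure of $\QQ(q)$, the matrix $\rho(g)$ is diagonalizable, and it is a polynomial in $\rho(g)^k$ for every $k\geq1$.
\item If $v(\zeta)=0$ for every eigenvalue $\zeta$ of $\rho(g)$, then $\rho(g)=1$.
\item If a subgroup $G$ of $CA_I$ contains no free group of rank two, then $\rho(G)$ is abelian.
\end{enumerate}
\end{lm}

\begin{proof}
Send $q$ to a transcendental number of modulus $1$ that is close to $1$. This embeds $\QQ(q)$ in $\CC$, and the invariant form becomes a positive definite Hermitian form. So $\rho(CA_I)$ is identified with a subgroup of a compact unitary group. In particular, its elements are diagonalizable.

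Choose a valuation of the algebraic closure that extends the order of vanishing at $q=1$. The characteristic polynomial of $\rho(g)$ reduces to $(x-1)^n$, so every eigenvalue reduces to $1$. The residue field has characteristic zero, so no root of unity other than $1$ reduces to $1$. Hence distinct eigenvalues have distinct $k$-th powers, and Point (i) follows by interpolation.

Under the hypothesis of (ii), the characteristic polynomials of $\rho(g)$ and of $\rho(g)^{-1}$ have coefficients in $\ZZ[q]$. They are exchanged by $q\mapsto q^{-1}$, because $\rho(g)$ preserves a non-degenerate Hermitian form. So they do not depend on $q$, and they are equal to $(x-1)^n$. Being diagonalizable, $\rho(g)$ is the identity.

In (iii), the group $\rho(G)$ contains no free group of rank two, since such a group would lift to $G$. By the theorem of Tits for linear groups in characteristic zero \cite[Theorem~1]{Tit}, it is virtually solvable. Its closure in the unitary group is then a virtually solvable compact Lie group, whose identity component is a torus. So there is $k\geq1$ such that $\rho(g)^k$ and $\rho(h)^k$ commute for all $g,h\in G$. By Point (i), $\rho(g)$ and $\rho(h)$ commute.
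\end{proof}

The \emph{stable length} of $g\in A_I$ is $\|g\|=\lim_{k\to\infty}\ell_I(g^k)/k$. It is invariant under conjugation, and it satisfies $\|g\|\leq\ell_I(g)$ and $\|g^k\|=|k|\,\|g\|$.

\begin{prp}\label{colored}
Let $N$ be a subgroup of $CA_I$ that contains no free group of rank two. There are an integer $r\leq d$, an injective homomorphism $\Phi:N\to\ZZ^r$ and a constant $c$ such that $|\Phi(g)|\leq c\,\|g\|$ for all $g\in N$. In particular, $N$ is free abelian and undistorted.
\end{prp}

\begin{proof}
By Lemma~\ref{one}(iii), the commutators of $N$ lie in the kernel of every $\rho$. So $N$ is abelian. By Theorem~\ref{kpi}, it embeds in $N\otimes\QQ$, which has dimension $r\leq d$.

Fix $\rho$. The matrices of $\rho(N)$ commute, are diagonalizable, and span a finite-dimensional space. So they are simultaneously diagonalizable over a finite extension of $\QQ(q)$, on which $v$ takes its values in $\frac1e\ZZ$ for some integer $e$. Each diagonal entry $\chi$ gives a homomorphism $\varphi=e\,v\circ\chi$ from $N$ to $\ZZ$. Theorem~\ref{rep}(iii), applied to the powers of $g$, bounds $|\varphi(g)|$ by a multiple of $\|g\|$.

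Now let $\rho$ vary. By Lemma~\ref{one}(ii), no non-trivial element of $N$ is killed by all these homomorphisms. So they span the dual space of $N\otimes\QQ$. We choose $r$ of them that form a basis, and take them as the coordinates of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Point (iii) is contained in Proposition~\ref{colored}. In general, we apply that proposition to $N=G\cap CA_I$. It shows that $N$ is finitely generated, that only finitely many of its elements have a given stable length, and that only the identity has stable length $0$. So each generator of $N$ has finitely many conjugates under $G$, and the centralizer of $N$ in $G$ has finite index.

The group $W_I$ is linear over $\mathbb R$, and it acts properly and cocompactly on a CAT(0) space by Moussong's theorem \cite[Chapter~12]{Dav}. Its subgroup $\theta_I(G)$ contains no free group of rank two, so it is virtually solvable \cite{Tit}. By the solvable subgroup theorem and the flat torus theorem \cite[II.7.8 and II.7.1]{BH}, it is finitely generated, virtually abelian and undistorted in $W_I$.

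Hence $G$ has a subgroup $G_1$ of finite index that contains $N$, centralizes $N$, and is such that $\theta_I(G_1)$ is free abelian of finite rank. For $g,h\in G_1$, the commutator $[g,h]$ lies in $N$, so it is central in $G_1$. Thus $[g,h]^{k^2}=[g^k,h^k]$, and this element has length at most $2k(\ell_I(g)+\ell_I(h))$. So $[g,h]$ has stable length $0$ and is trivial. Therefore $G_1$ is abelian and finitely generated. By Theorem~\ref{kpi}, it is free abelian of some rank $r\leq d$.

Write $G_1=N\times M$, where $\theta_I$ is injective on $M$, and let $g=g'g''$ with $g'\in N$ and $g''\in M$. Since $\theta_I(M)$ is undistorted in $W_I$, the word length of $g''$ in $M$ is bounded by a multiple of $\ell_I(g)$. The same is then true of $\ell_I(g')\leq\ell_I(g)+\ell_I(g'')$. By Proposition~\ref{colored}, it is also true of the word length of $g'$ in $N$. So $G_1$ is undistorted, and Point (ii) follows.

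Finally, let $G_2\cong\ZZ^r$ be the intersection of the conjugates of $G_1$ in $G$, and let $G_3$ be its centralizer in $G$. The center of $G_3$ has finite index, so its commutator subgroup is finite by Schur's theorem. As $A_I$ is torsion-free, $G_3$ is free abelian of rank $r$. The quotient $G/G_3$ is a finite subgroup of $GL_r(\ZZ)$, so it embeds in $GL_r(\ZZ/3)$ by Minkowski's lemma. This proves Point (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The subgroups in Point (i) contain no free group of rank two, so Theorem~\ref{main} applies to them.

An abelian subgroup is free abelian of finite rank and undistorted, so the stable length is bounded below on it by a norm. Each of its generators then has finitely many conjugates under the normalizer, which gives (ii). In particular $\|g\|>0$ for $g\neq1$, and (iii) follows from $|m|\,\|g\|=|n|\,\|g\|$.

For (iv), let $F$ be the free group on the given words and let $G$ be its image in $A_I$. Let $F_0$ be the intersection of the kernels of all homomorphisms from $F$ to the symmetric group of degree $3^{|I|^2}$. It has finite index, and a finite generating set of it can be computed. By Theorem~\ref{main}(i), the group $G$ contains no free group of rank two if and only if the image of $F_0$ is abelian. This can be tested, since the word problem is uniformly solvable in Artin-Tits groups \cite[\S1]{OAI1}.
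\end{proof}

\end{document}
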